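\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\step}[1]{\smallskip\underline{\emph{#1}}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\inr}{inr}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dom}{dom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Convex barycenters and total profiles]{Convex barycenters of compact sets\\ and joint convexity\\ of total isoperimetric profiles}
\author{Claude}
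\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a reverse Brunn--Minkowski theorem for parallel volumes. Given compact sets in $\R^N$ of positive measure, every Minkowski combination of their convex hulls contains a convex body whose volume equals the geometric mean of their volumes, and whose parallel volume at each distance is at most the geometric mean of their parallel volumes. As a consequence, the least parallel volume of a subset of volume $v$ of a convex body $K$ is attained by a convex set, and is jointly log-convex in $\log v$ and $K$. For the total isoperimetric profile $J$, we deduce in every dimension that $J(v;K)/v$ is jointly convex in $\log v$ and $K$, that $J^{N/(N-1)}$ is convex in $v$, and that $J$ is of class $\mathrm C^1$ along outer parallel bodies. We also obtain a Pr\'ekopa theorem for liquid drops.
\end{abstract}

\maketitle

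\section{Introduction}

Let $K\subset\R^N$, $N\ge2$, be a convex body, let $B$ be the closed unit ball, and let $\oplus$ denote Minkowski addition. For $v\in(0,|K|]$, the \emph{total isoperimetric profile} of $K$ is
\[
J(v;K)=\inf\{\,\Per(E): E\subset K,\ |E|=v\,\},
\]
with the perimeter measured in the whole space. Its counterpart at a finite scale $t>0$ is the \emph{concentration profile}
\[
V_t(v;K)=\inf\{\,|E\oplus tB| : E\subset K\text{ compact},\ |E|=v\,\}.
\]
If $K$ contains a ball of volume $v$, the Brunn--Minkowski inequality solves both problems. For larger volumes the classical symmetrizations are of no help, because they do not preserve the constraint $E\subset K$.

In the plane, the minimizers for $J$ are explicit unions of discs \cite{SZ97,LS22}. From this description, Leonardi and Saracco \cite{LS22} showed that $J^2$ is convex in $v$. Fattah, Ftouhi, and Saracco \cite{FFS26} used it to determine how $J$ changes when $K$ is replaced by its parallel bodies, and they left the case $N\ge3$ open. There, no explicit description is available. Convexity of minimizers was proved under a great circle condition in \cite{SZ97}, for bodies of revolution in \cite{Ros03}, and above the volume of the Cheeger set in \cite{ACC05,AC09}. Replacing the container by a convex potential leads to a question of Almgren, studied in the plane in \cite{McC98,DG18}, for small volumes in \cite{FM11}, for large volumes in \cite{CC06,BDG26}, and in $\R^3$ under further assumptions in \cite{IK24}.

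\smallskip
Our main result, Theorem~\ref{thm:main}, provides a substitute for symmetrization which acts on several sets and at all scales at once. Given compact sets $E_1,\dots,E_n$ of positive measure and positive weights $\theta_i$ with sum one, it produces a convex body $C$ such that
\begin{equation}\label{eq:intro}
\begin{gathered}
C\subset\bigoplus_i\theta_i\conv E_i,
\qquad
|C|=\prod_i|E_i|^{\theta_i},
\\
|C\oplus tB|\le\prod_i|E_i\oplus tB|^{\theta_i},\qquad\forall\,t\ge0.
\end{gathered}
\end{equation}
The inclusion holds in the stronger sense of the convex order. We call $C$ a \emph{convex barycenter} of the sets $E_i$.

For $n=1$, the theorem says that a compact set can be replaced, within its convex hull, by a convex body of the same volume without increasing any parallel volume. For $n\ge2$, it is of interest even for convex sets. The full Minkowski combination satisfies the inequalities opposite to those in \eqref{eq:intro}, by Brunn--Minkowski. Moreover, differentiating \eqref{eq:intro} at $t=0$ gives
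\[
\frac{\Per(C)}{|C|}\le\sum_i\theta_i\frac{\Per(E_i)}{|E_i|}.
\]
With the full combination in place of $C$, this is equivalent to an inequality proposed by Dembo, Cover, and Thomas \cite{DCT91}, which is false for $N\ge3$ \cite{FGM03}.

\smallskip
We then turn to the dependence of the profiles on their arguments. By Theorem~\ref{thm:joint}, both
\[
\log V_t(v;K)\qquad\text{and}\qquad\frac{J(v;K)}{v}
\]
are jointly convex in $(\log v,K)$, where bodies are combined by Minkowski addition. This has three consequences in every dimension. First, $J^{N/(N-1)}$ is convex in $v$, see Corollary~\ref{cor:power}. This mirrors Kuwert's theorem \cite{Kuw03} that the same power of the \emph{relative} profile is concave. Second, the joint $\mathrm C^1$ regularity found in \cite{FFS26} persists along outer parallel bodies, see Theorem~\ref{thm:flow}. Third, the same argument shows that the least energy per unit volume of a drop in a jointly convex potential is convex in the parameters, see Theorem~\ref{thm:drops}.

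\smallskip
The barycenter comes from a concave maximization problem over convex functions, similar to those in \cite{RC98,DSS11}. Its optimality conditions compare $C$ with the sets $E_i$ on the regions where the maximizer is affine, including those of lower dimension. On each such region $C$ is a piece of a ball, so that the Brunn--Minkowski inequality can be used there without loss. The idea of estimating Minkowski sums by adding gradients of convex functions is taken from \cite{McC97,ADM99}. No regularity theory is needed.

\smallskip
Section~\ref{sec:prelim} contains the notation and two preparatory lemmas. Barycenters are constructed in Section~\ref{sec:bary} and applied to profiles and drops in Section~\ref{sec:profiles}. Section~\ref{sec:limits} records what the method does not give.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
A convex body is a compact convex set with non-empty interior. We write $\av{\varphi}{F}$ for the mean of $\varphi$ over $F$. For a convex function $\varphi$, we denote by $\varphi^*$ its Legendre transform and by $\partial\varphi$ its subdifferential.

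Weights $\theta_1,\dots,\theta_n>0$ with sum one are fixed, and sums and products over $i$ run from $1$ to $n$. A tuple $\varphi=(\varphi_0,\varphi_1,\dots,\varphi_n)$ of finite convex functions on $\R^N$ is \emph{admissible} if
\[
\varphi_0\Bigl(\sum_i\theta_ix_i\Bigr)\le\sum_i\theta_i\varphi_i(x_i),
\qquad\forall\,x_1,\dots,x_n\in\R^N.
\]
This implies $\sum_i\theta_i\varphi_i^*\le\varphi_0^*$. We let $\A_R$ be the set of admissible tuples of $R$-Lipschitz functions. It is convex, and it is invariant under the addition of constants $c_i$ with $c_0=\sum_i\theta_ic_i$.

For $\Gamma,\Gamma'\subset\R^N\times\R^N$ and $A\subset\R^N$, we set
\begin{align*}
\Gamma(A)&=\{\,z:(p,z)\in\Gamma\text{ for some }p\in A\,\},\\
\Gamma+\Gamma'&=\{\,(p,z+z'):(p,z)\in\Gamma,\ (p,z')\in\Gamma'\,\},
\end{align*}
and we let $\dom\Gamma$ be the projection of $\Gamma$ on the first factor. We call $\Gamma$ a \emph{gradient set} if it is compact and there is a function $U\colon\dom\Gamma\to\R$ such that
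\[
U(p')\ge U(p)+z\cdot(p'-p),\qquad\forall\,(p,z)\in\Gamma,\ p'\in\dom\Gamma.
\]
Sums of gradient sets are gradient sets. Such a set is cyclically monotone. Since convex functions are differentiable almost everywhere, almost every $z\in\Gamma(\R^N)$ corresponds to exactly one $p$. Hence
\[
\mu_\Gamma(A)=|\Gamma(A)|
\]
defines a finite Borel measure.

\subsection{Preliminaries}
We use the Brunn--Minkowski and Pr\'ekopa--Leindler inequalities and Blaschke's selection theorem as found in \cite{Sch14}. From \cite{Vil09} we take the following facts on quadratic optimal transport between measures of equal mass, supported in a fixed compact set. A plan is optimal if and only if its support is cyclically monotone. Weak limits of optimal plans are optimal. The optimal plan is unique if one marginal is absolutely continuous.

Every convex body $C$ satisfies
\begin{equation}\label{eq:moment}
\max_C|x|\le2\cdot4^N\av{|x|}{C}.
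\end{equation}
Indeed, if $x_0$ attains the maximum, then $|x|\ge|x_0|/2$ on $\frac34x_0+\frac14C\subset C$.

Given a symmetric positive definite matrix $M$, we put $q(h)=\frac12M^{-1}h\cdot h$, so that $q^*(p)=\frac12Mp\cdot p$.

\begin{lemma}[Operations on admissible tuples]\label{lem:operations}
Let $\varphi,\psi\in\A_R$, let $k,\varepsilon>0$, and let $A\neq\emptyset$ be a compact set on which $\varphi_0^*$ is finite. Each of the following formulas, applied for $i=0,\dots,n$, defines an element of $\A_R$:
\begin{enumerate}[label=(\roman*)]
\item $x\mapsto\frac1k\log\bigl(e^{k\varphi_i(x)}+\varepsilon e^{k\psi_i(x)}\bigr)$;
\item $z\mapsto-\frac1k\log\int e^{-k(\varphi_i(z-h)+q(h))}\,\mathrm dh$;
\item $x\mapsto\frac1k\log\int e^{k(\varphi_i(x+h)-q(h))}\,\mathrm dh$;
\item $z\mapsto\max_{p\in A}\{p\cdot z-\varphi_i^*(p)-q^*(p)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Operations (i)--(iii) are order preserving and commute with translations and with the addition of constants, so they preserve the Lipschitz bound. Convexity and admissibility follow in (i) because $(a,b)\mapsto\log(e^a+\varepsilon e^b)$ is convex and nondecreasing, in (ii) from the Pr\'ekopa--Leindler inequality, and in (iii) from H\"older's inequality.

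In (iv), we have $A\subset RB$. Each $\varphi_i^*$ is lower semicontinuous and bounded below, and $\sum_i\theta_i\varphi_i^*\le\varphi_0^*$. Thus every $\varphi_i^*$ is finite on $A$, the maxima are attained, and the resulting tuple is admissible.
\end{proof}

The next lemma is a real counterpart of Dinew's inequality for mixed Monge--Amp\`ere measures \cite{Din09}, and is close to convexity along generalized geodesics \cite[Ch.~9]{AGS08}. We include a proof of the form that we need.

\begin{lemma}[Fiberwise Brunn--Minkowski inequality]\label{lem:BM}
Let $\Gamma,\Gamma'$ be gradient sets.
\begin{enumerate}[label=(\roman*)]
\item If $\mu_\Gamma\ge a^N\nu$ and $\mu_{\Gamma'}\ge b^N\nu$, for a finite Borel measure $\nu$ and positive Borel functions $a,b$, then $\mu_{\Gamma+\Gamma'}\ge(a+b)^N\nu$.
\item If $\dom\Gamma\subset\dom\Gamma'$, then $\mu_{\Gamma+\Gamma'}\ge\mu_\Gamma$.
\end{enumerate}
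\end{lemma}

\begin{proof}
We start with (i). Approximating $a,b$ from below by countably valued functions and using inner regularity, we may assume that $a,b$ are constant and that $\nu$ is supported in a compact set $A$. It is enough to prove that $|(\Gamma+\Gamma')(A)|\ge(a+b)^N\nu(A)$.

Weighting the Lebesgue measure on $\Gamma(A)$ by the density of $\nu$ with respect to $\mu_\Gamma$, we obtain a measure $\gamma$ on $\Gamma$ whose first marginal is $\nu$ and whose second marginal $\lambda$ has density at most $a^{-N}$. It is the unique optimal plan between $\nu$ and $\lambda$. We define $\gamma'$ and $\lambda'$ from $\Gamma'$ in the same way. Let $\nu_j\rightharpoonup\nu$ be finitely supported measures on $A$ of the same mass as $\nu$, and let $\gamma_j,\gamma_j'$ be optimal plans from $\nu_j$ to $\lambda,\lambda'$. Then $\gamma_j\rightharpoonup\gamma$ and $\gamma_j'\rightharpoonup\gamma'$.

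Let $\Gamma_\eta,\Gamma'_\eta$ be the closed $\eta$-neighborhoods of $\Gamma,\Gamma'$. For an atom $p$ of $\nu_j$, set
\[
G_p=\{\,z:(p,z)\in\Gamma_\eta\cap\operatorname{spt}\gamma_j\,\},
\qquad
w_p=\gamma_j(\{p\}\times G_p),
\]
and define $G'_p,w'_p$ likewise. Then $|G_p|\ge a^Nw_p$ and $|G'_p|\ge b^Nw'_p$. Both $w_p$ and $w'_p$ are at most $\nu_j(\{p\})$, and their sums over $p$ tend to $\nu(A)$ as $j\to\infty$. Therefore $\sum_p\min\{w_p,w'_p\}\to\nu(A)$.

For distinct atoms $p,\tilde p$, the monotonicity of the two supports shows that $G_p\oplus G'_p$ and $G_{\tilde p}\oplus G'_{\tilde p}$ lie on opposite sides of a hyperplane orthogonal to $p-\tilde p$. By the Brunn--Minkowski inequality,
\[
|(\Gamma_\eta+\Gamma'_\eta)(A)|\ge\sum_p|G_p\oplus G'_p|\ge(a+b)^N\sum_p\min\{w_p,w'_p\}.
\]
We let $j\to\infty$ and then $\eta\to0$. The compact sets on the left decrease to $(\Gamma+\Gamma')(A)$, which proves (i).

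For (ii), take $a=1$, a compact set $A\subset\dom\Gamma$, and let $\nu$ be the restriction of $\mu_\Gamma$ to $A$. Repeat the argument with $G'_p$ consisting of a single point of $\Gamma'(\{p\})$.
\end{proof}

\section{Convex barycenters}\label{sec:bary}

In this section $E_1,\dots,E_n$ are compact sets of positive measure, contained in the ball $DB$, and $v=\prod_i|E_i|^{\theta_i}$.

\subsection{The dual problem}
For $R>0$ and $\chi\in\A_R$, let
\[
\Psi(\chi)=\int_{\R^N}\min\Bigl\{0,\frac{|x|^2}2+\chi_0(x)\Bigr\}\,\mathrm dx-v\sum_i\theta_i\av{\chi_i}{E_i}.
\]

\begin{lemma}[Optimality conditions]\label{lem:dual}
The functional $\Psi$ has a maximizer $\chi$ in $\A_R$. The set
\begin{equation}\label{eq:C}
C=\bigl\{\,x:\tfrac12|x|^2+\chi_0(x)\le0\,\bigr\}
\end{equation}
is a convex body with $|C|=v$ and $\av{|x|^2}{C}\le D^2$. Moreover,
\begin{equation}\label{eq:almost}
\av{\varphi_0}{C}\le\sum_i\theta_i\av{\varphi_i}{E_i}+\frac{D^2}{2R},\qquad\forall\,\varphi\in\A_1,
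\end{equation}
and, for all $\psi\in\A_R$ and $k>0$,
\begin{equation}\label{eq:exp}
\int_Ce^{k(\psi_0-\chi_0)}\le\prod_i\Bigl(\int_{E_i}e^{k(\psi_i-\chi_i)}\Bigr)^{\theta_i}.
\end{equation}
\end{lemma}

\begin{proof}
\step{Step (i): Existence.}
Adding to $\chi_1,\dots,\chi_n$ constants with weighted sum zero, we may assume that $\chi_i(0)=a$ for all $i\ge1$. Then $b=\chi_0(0)\le a$ and
\[
\Psi(\chi)\le\int\min\bigl\{0,\tfrac12|x|^2+R|x|+b\bigr\}\,\mathrm dx-va+vRD.
\]
The integral is nonpositive, and it tends to $-\infty$ superlinearly as $b\to-\infty$. Hence $a$ and $b$ are bounded along a maximizing sequence, and the Arzel\`a--Ascoli theorem gives a maximizer $\chi$.

\step{Step (ii): First variation.}
Suppose that $\chi^\varepsilon\in\A_R$ and that $(\chi^\varepsilon-\chi)/\varepsilon\to\omega$ locally uniformly as $\varepsilon\downarrow0$. The zero set of the strictly convex function $\frac12|x|^2+\chi_0$ is negligible, so maximality gives
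\begin{equation}\label{eq:variation}
\int_C\omega_0\le v\sum_i\theta_i\av{\omega_i}{E_i}.
\end{equation}
The choice $\chi^\varepsilon=\chi\pm\varepsilon$ yields $|C|=v$. The choice $\chi_i^\varepsilon=\frac1k\log(e^{k\chi_i}+\varepsilon e^{k\psi_i})$, allowed by Lemma~\ref{lem:operations}\,(i), yields
\[
\av{e^{k(\psi_0-\chi_0)}}{C}\le\sum_i\theta_i\av{e^{k(\psi_i-\chi_i)}}{E_i}.
\]
We add to $\psi_1,\dots,\psi_n$ constants with weighted sum zero which make the $n$ means on the right equal. The arithmetic mean then becomes the geometric one, and \eqref{eq:exp} follows from $|C|=\prod_i|E_i|^{\theta_i}$.

\step{Step (iii): Bounds independent of $R$.}
For $\alpha\in(0,1)$, let $\tau_i(\alpha)$ be the least $\tau$ such that $|E_i\cap\{\chi_i\le\tau\}|\ge\alpha|E_i|$, so that $\int_0^1\tau_i=\av{\chi_i}{E_i}$. By admissibility and the Brunn--Minkowski inequality,
\[
\Bigl|DB\cap\Bigl\{\chi_0\le\sum_i\theta_i\tau_i(\alpha)\Bigr\}\Bigr|\ge\alpha v.
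\]
Thus, a set $F\subset DB$ of measure $v$ which minimizes $\int_F\chi_0$ satisfies $\av{\chi_0}{F}\le\sum_i\theta_i\av{\chi_i}{E_i}$. It follows that $\Psi(\chi)\le\frac12\int_F|x|^2\le vD^2/2$. Setting $\Delta=\av{\chi_0}{C}-\sum_i\theta_i\av{\chi_i}{E_i}$, this reads
\[
\av{|x|^2}{C}+2\Delta\le D^2.
\]
On the other hand, \eqref{eq:variation} with $\chi^\varepsilon=(1-\varepsilon)\chi+\varepsilon R\varphi$ gives
\[
R\Bigl(\av{\varphi_0}{C}-\sum_i\theta_i\av{\varphi_i}{E_i}\Bigr)\le\Delta,\qquad\forall\,\varphi\in\A_1.
\]
This proves \eqref{eq:almost}. Taking $\varphi=0$ shows that $\Delta\ge0$, whence the moment bound.
\end{proof}

\subsection{Proof of the barycenter theorem}
We fix $R$, $\chi$, and $C$ as in Lemma~\ref{lem:dual}. For a symmetric positive definite $M$ and $i=0,\dots,n$, let
\[
S_i(F,A)=\{\,x+Mp: x\in F,\ p\in A\cap\partial\chi_i(x)\,\}.
\]
The displacement by $Mp$ opens up the creases of $\chi_i$. The following comparison therefore also sees regions of lower dimension.

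\begin{lemma}[Comparison of the lifted sets]\label{lem:lift}
For every compact set $A\subset\partial\chi_0(C)$,
\[
|S_0(\interior C,A)|\le\prod_i|S_i(E_i,A)|^{\theta_i}.
\]
\end{lemma}

\begin{proof}
We may assume that $A\ne\emptyset$. For $i=0,\dots,n$, let
\[
f_i(z)=\min_x\{\chi_i(x)+q(z-x)\},
\]
with minimum point $x_i(z)$. Then $f_i$ is convex and of class $\mathrm C^1$, and $f_i^*=\chi_i^*+q^*$. The only way of writing $z=x+Mp$ with $p\in\partial\chi_i(x)$ is to take $x=x_i(z)$ and $p=\nabla f_i(z)$. Hence
\[
S_i(F,A)=\{\,z: x_i(z)\in F,\ \nabla f_i(z)\in A\,\}.
\]
For $0<L<k$, define
\begin{align*}
f_i^A(z)&=\max_{p\in A}\{p\cdot z-f_i^*(p)\},\\
f_i^k(z)&=-\frac1k\log\int e^{-k(\chi_i(x)+q(z-x))}\,\mathrm dx,\\
\psi_i(x)&=\frac1k\log\int e^{(k-L)f_i^k(z)+Lf_i^A(z)-kq(z-x)}\,\mathrm dz.
\end{align*}
By Lemma~\ref{lem:operations} and the convexity of $\A_R$, we have $\psi\in\A_R$. Notice that $f_i^A\le f_i$, with equality at $z$ exactly when $\nabla f_i(z)\in A$. By Fubini's theorem,
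\begin{equation}\label{eq:fubini}
\int_Fe^{k(\psi_i-\chi_i)}\,\mathrm dx=\int e^{-L(f_i^k(z)-f_i^A(z))}\,\kappa^k_{i,z}(F)\,\mathrm dz,
\end{equation}
where $\kappa^k_{i,z}$ is the probability measure with density $e^{k(f_i^k(z)-\chi_i(x)-q(z-x))}$. As $k\to\infty$, Laplace's method gives $f_i^k(z)\to f_i(z)$ and $\kappa^k_{i,z}\rightharpoonup\delta_{x_i(z)}$.

For bounded $F$ and large $k$, the integrands on the right of \eqref{eq:fubini} have a common integrable bound. Indeed, $\chi_i(x)+q(z-x)\ge f_i(z)+q(x-x_i(z))$, so that $f_i^k\ge f_i$ as soon as $\int e^{-kq}\le1$. The integrand is then at most one. Further, $\int e^{-k(R|h|+q(h))}\,\mathrm dh\ge e^{-k}$ for large $k$, so that $f_i^k\le\chi_i+1$. The density of $\kappa^k_{i,z}$ is thus at most $e^{k(1+R|z-x|-q(z-x))}$, which is less than $e^{-|z|}$ for $x\in F$ and $|z|$ large, uniformly in $k$.

We insert \eqref{eq:fubini} in \eqref{eq:exp} and let $k\to\infty$. Using Fatou's lemma on the left, and its reverse form together with the closedness of $E_i$ on the right, we get
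\[
\int_{\{x_0(z)\in\interior C\}}e^{-L(f_0-f_0^A)}\,\mathrm dz
\le\prod_i\Bigl(\int_{\{x_i(z)\in E_i\}}e^{-L(f_i-f_i^A)}\,\mathrm dz\Bigr)^{\theta_i}.
\]
The domains of integration are bounded, and the claim follows as $L\to\infty$.
\end{proof}

\begin{lemma}[Parallel volumes]\label{lem:parallel}
For every $t>0$, the body \eqref{eq:C} satisfies
\[
|C\oplus tB|\le\prod_i|E_i\oplus tB|^{\theta_i}.
\]
\end{lemma}

\begin{proof}
\step{Step (i): The balls defining $C$.}
Let $u=\chi_0^*$. If $y\in C$, then $u(p)\ge p\cdot y+\frac12|y|^2$ for all $p$. Therefore, wherever $u$ is finite, the quantities
\[
r(p)=\sqrt{|p|^2+2u(p)},\qquad s(p)=\frac t{r(p)}
\]
are well defined and positive, and $C$ lies in the ball of center $-p$ and radius $r(p)$. For $y\in\partial u(p)$ we have
\begin{equation}\label{eq:ball}
|y|^2+2\chi_0(y)=|y+p|^2-r(p)^2.
\end{equation}
So the convex set $C_p=C\cap\partial u(p)$ is the intersection of $\partial u(p)$ with this ball.

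Let $y\in C_p$ and $\xi=(y+p)/r(p)\in B$. For $p'=p+h$ with $u(p')<\infty$, put $d=u(p')-u(p)-y\cdot h\ge0$. Expanding the square gives
\begin{equation}\label{eq:identity}
r(p')^2=\bigl(r(p)+\xi\cdot h\bigr)^2+(I-\xi\otimes\xi)h\cdot h+2d.
\end{equation}
In particular, $r(p')\ge r(p)+\xi\cdot h$. It follows that
\begin{align*}
\Gamma_0&=\{\,(p,\,y+s(p)(y+p)): y\in C_p\,\},\\
\Gamma_i&=\{\,(p,\,x+s(p)(y+p)): y\in C_p,\ x\in E_i,\ p\in\partial\chi_i(x)\,\},\qquad i\ge1,
\end{align*}
are gradient sets, with potentials $\chi_i^*+tr$. They are compact because $u(p)=p\cdot y-\chi_0(y)$ is continuous on the compact set $\{(p,y):y\in C_p\}$. Since $s(p)(y+p)\in tB$,
\begin{equation}\label{eq:range}
\mu_{\Gamma_i}(\R^N)\le|E_i\oplus tB|,\qquad i\ge1.
\end{equation}

\step{Step (ii): Covering the parallel body of $C$.}
Let $P=\partial\chi_0(\interior C)$, a $\sigma$-compact set. We claim that
\begin{equation}\label{eq:cover}
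|C\oplus tB|\le\mu_{\Gamma_0}(P).
\end{equation}
Given $z\in\interior(C\oplus tB)$, let $p$ minimize $p'\mapsto u(p')+tr(p')-p'\cdot z$. This function is lower semicontinuous and infinite outside $RB$, so $p$ exists. With $s=s(p)$, we have $tr(p')\le\frac s2r(p')^2+\frac{t^2}{2s}$, with equality at $p'=p$. Hence $p$ also minimizes
\[
p'\mapsto(1+s)u(p')+\frac s2|p'|^2-p'\cdot z,
\]
that is, $z=y+s(y+p)$ for some $y\in\partial u(p)$. Moreover,
\[
(1+s)|y+p|=|z+p|<r(p)+t=(1+s)r(p).
\]
By \eqref{eq:ball}, $y\in\interior C$. Thus $z\in\Gamma_0(P)$, and \eqref{eq:cover} follows.

\step{Step (iii): Freezing the coefficients.}
For $p\in P$, let $y_p$ be the point of $\partial u(p)$ nearest to $-p$, and let $\xi_p=(y_p+p)/r(p)$. These are Borel functions of $p$, with $y_p\in\interior C$ and $|\xi_p|<1$.

Fix $\eta>0$. We claim that, up to a $\mu_{\Gamma_0}$-null set, $P$ is a countable disjoint union of compact sets $A$ with the following properties. The map $p\mapsto y_p$ is continuous on $A$. There are numbers $0<s_-<s_+$ with $1+s_+\le(1+\eta)(1+s_-)$, and a symmetric positive definite matrix $M$, such that for all $p,p'\in A$ the number
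\[
\sigma=\frac{2t}{r(p)+r(p')+\xi_p\cdot(p'-p)}
\]
satisfies
\begin{equation}\label{eq:pinch}
s_-<\sigma<s_+,
\qquad
(1+s_-)M\le\sigma\,(I-\xi_p\otimes\xi_p)\le(1+s_+)M.
\end{equation}
Indeed, given $\bar p\in P$, choose $s_-<s(\bar p)<s_+$ close to each other and
\[
M=\frac{s(\bar p)}{1+s(\bar p)}\,(I-\xi_{\bar p}\otimes\xi_{\bar p}).
\]
All inequalities in \eqref{eq:pinch} are strict for $p=p'=\bar p$. They persist whenever the triples $(p,r(p),\xi_p)$ and $(p',r(p'),\xi_{p'})$ lie in a small neighborhood of $(\bar p,r(\bar p),\xi_{\bar p})$. Countably many such neighborhoods cover all triples, and Lusin's theorem gives the claim.

Fix one such $A$. Taking $p'=p$ shows that $s_-<s(p)<s_+$ on $A$. For $p,p'=p+h\in A$, identity \eqref{eq:identity} with $y=y_p$ becomes
\[
t\bigl(r(p')-r(p)-\xi_p\cdot h\bigr)=\sigma\Bigl(d+\tfrac12(I-\xi_p\otimes\xi_p)h\cdot h\Bigr).
\]
By \eqref{eq:pinch}, this lies between $s_-d+(1+s_-)q^*(h)$ and $s_+d+(1+s_+)q^*(h)$. Consequently, the graphs $Z_-$ and $Z_+$ over $A$ of the maps
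\begin{align*}
\zeta_-(p)&=s(p)(y_p+p)-s_-y_p-(1+s_-)Mp,\\
\zeta_+(p)&=s_+y_p+(1+s_+)Mp-s(p)(y_p+p)
\end{align*}
are gradient sets, with potentials $tr-s_-u-(1+s_-)q^*$ and $s_+u+(1+s_+)q^*-tr$.

\step{Step (iv): The estimate on one piece.}
Consider the finite measure $\nu(A')=|S_0(\interior C,A'\cap A)|$. For $p\in A$ and $y\in C_p$, writing $s=s(p)$, we have
\[
y+s(y+p)+\zeta_+(p)=(1+s_+)(y'+Mp),
\qquad
y'=\frac{(1+s)y+(s_+-s)y_p}{1+s_+},
\]
and $y'\in C_p\cap\interior C$. Lemma~\ref{lem:BM}\,(ii), applied to the part of $\Gamma_0$ over $A$ and to $Z_+$, gives
\begin{equation}\label{eq:upper}
\mu_{\Gamma_0}(A)\le(1+s_+)^N\nu(A).
\end{equation}

For the opposite estimate, consider the gradient sets
\begin{align*}
\Lambda_0&=\{\,(p,\,s_-(y+Mp)): p\in A,\ y\in C_p\,\},\\
\Lambda_i&=\{\,(p,\,x+Mp): x\in E_i,\ p\in A\cap\partial\chi_i(x)\,\},\qquad i\ge1.
\end{align*}
We have $\Lambda_i+\Lambda_0+Z_-\subset\Gamma_i$, because
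\[
(x+Mp)+s_-(y+Mp)+\zeta_-(p)=x+s(y''+p),
\quad
y''=\frac{s_-y+(s-s_-)y_p}{s}\in C_p.
\]
Clearly $\mu_{\Lambda_0}\ge s_-^N\nu$. Let $\rho_i$ be the density with respect to $\nu$ of the absolutely continuous part of $\mu_{\Lambda_i}$. We apply Lemma~\ref{lem:lift} to the intersections of $A$ with small closed balls. By the Besicovitch differentiation theorem, $\prod_i\rho_i^{\theta_i}\ge1$ holds $\nu$-almost everywhere. In particular, each $\rho_i$ is positive $\nu$-almost everywhere, and the two parts of Lemma~\ref{lem:BM} give
\[
\mu_{\Gamma_i}(A)\ge\mu_{\Lambda_i+\Lambda_0}(A)\ge\int\bigl(\rho_i^{1/N}+s_-\bigr)^N\,\mathrm d\nu.
\]
Using H\"older's inequality twice, and then \eqref{eq:upper}, we obtain
\[
\prod_i\mu_{\Gamma_i}(A)^{\theta_i}
\ge\int\Bigl(\prod_i\rho_i^{\theta_i/N}+s_-\Bigr)^N\mathrm d\nu
\ge(1+s_-)^N\nu(A)
\ge\frac{\mu_{\Gamma_0}(A)}{(1+\eta)^N}.
\]

\step{Step (v): Conclusion.}
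We sum over the disjoint pieces $A$. By \eqref{eq:cover}, H\"older's inequality, and \eqref{eq:range},
\[
|C\oplus tB|\le(1+\eta)^N\sum_A\prod_i\mu_{\Gamma_i}(A)^{\theta_i}\le(1+\eta)^N\prod_i|E_i\oplus tB|^{\theta_i}.
\]
It remains to let $\eta\to0$.
\end{proof}

\begin{theorem}[Convex barycenters]\label{thm:main}
Let $E_1,\dots,E_n\subset\R^N$ be compact sets of positive measure, and let $\theta_1,\dots,\theta_n>0$ have sum one. There exists a convex body $C$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|C|=\prod_i|E_i|^{\theta_i}$;
\item $\av{\varphi_0}{C}\le\sum_i\theta_i\av{\varphi_i}{E_i}$ for every admissible tuple $\varphi$;
\item $|C\oplus tB|\le\prod_i|E_i\oplus tB|^{\theta_i}$ for every $t\ge0$.
\end{enumerate}
Property (ii) implies that $C\subset\bigoplus_i\theta_iK_i$ whenever the $K_i$ are convex bodies with $E_i\subset K_i$.
\end{theorem}

\begin{proof}
Let $C_R$ be the body given by Lemma~\ref{lem:dual}. These bodies have volume $v$, and they are uniformly bounded by \eqref{eq:moment}. Along a sequence $R\to\infty$, they converge in the Hausdorff metric to a convex body $C$. Then (i) holds, and (iii) follows from Lemma~\ref{lem:parallel}.

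By \eqref{eq:almost} and homogeneity, (ii) holds for Lipschitz tuples. Given any admissible $\varphi$, the functions $x\mapsto\inf_y\{\varphi_i(y)+L|x-y|\}$ form, for large $L$, a Lipschitz admissible tuple which agrees with $\varphi$ on $C\cup DB$. This proves (ii). For the last assertion, let $\varphi_i$ be the distance from $K_i$, and let $\varphi_0$ be the distance from $\bigoplus_i\theta_iK_i$.
\end{proof}

\subsection{The infinitesimal form}

\begin{corollary}[Barycenters of sets of finite perimeter]\label{cor:per}
Let $E_1,\dots,E_n$ have finite perimeter and positive measure, with $\int_{E_i}(1+|x|)\,\mathrm dx<\infty$. There exists a convex body $C$ satisfying (i) and (ii) of Theorem~\ref{thm:main}, and
\[
\frac{\Per(C)}{|C|}\le\sum_i\theta_i\frac{\Per(E_i)}{|E_i|}.
\]
\end{corollary}

\begin{proof}
For compact sets with smooth boundary, differentiate (iii) at $t=0$, where it is an equality. Bounded sets of finite perimeter are limits of uniformly bounded smooth sets, in measure and in perimeter \cite[Thm.~13.8]{Mag12}. The corresponding barycenters are uniformly bounded, and the limit of a subsequence has the required properties.

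In general, apply the bounded case to $E_i\cap jB$, whose perimeter is at most $\Per(E_i)$, and let $j\to\infty$. The barycenters stay bounded by \eqref{eq:moment} and by (ii) with $\varphi_i=|x|$. The means in (ii) converge, possibly to $+\infty$, since convex functions have affine minorants.
\end{proof}

\section{Convexity of the profiles}\label{sec:profiles}

\subsection{Joint convexity}

\begin{theorem}[Joint convexity of the profiles]\label{thm:joint}
The infima defining $V_t(v;K)$ and $J(v;K)$ are attained by convex bodies. Moreover, let $K^0,K^1\subset\R^N$ be convex bodies, let $0<v_j\le|K^j|$ for $j=0,1$, and for $\theta\in(0,1)$ set
\[
K^\theta=(1-\theta)K^0\oplus\theta K^1,\qquad v_\theta=v_0^{1-\theta}v_1^\theta.
\]
Then, for every $t>0$,
\begin{align}
V_t(v_\theta;K^\theta)&\le V_t(v_0;K^0)^{1-\theta}\,V_t(v_1;K^1)^\theta,\label{eq:jointV}\\
\frac{J(v_\theta;K^\theta)}{v_\theta}&\le(1-\theta)\frac{J(v_0;K^0)}{v_0}+\theta\,\frac{J(v_1;K^1)}{v_1}.\label{eq:jointJ}
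\end{align}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main} and Corollary~\ref{cor:per} with $n=1$, both problems have minimizing sequences of convex bodies. Blaschke's theorem gives convex minimizers. A barycenter of minimizers for $(v_0,K^0)$ and $(v_1,K^1)$ is a competitor for $(v_\theta,K^\theta)$, and the two inequalities follow.
\end{proof}

\subsection{Consequences of the joint convexity}

\subsubsection{Dependence on the volume}

\begin{corollary}[Convexity of the renormalized profile]\label{cor:power}
For every convex body $K\subset\R^N$, the function $v\mapsto J(v;K)^{N/(N-1)}$ is convex on $(0,|K|]$.
\end{corollary}

\begin{proof}
Assume that $0\in K$, and let $j(s)=J(1;sK)$ for $s\ge|K|^{-1/N}$. This function is convex by \eqref{eq:jointJ} and nonincreasing by inclusion. Hence $\Phi(w)=j(w^{1/N})^{N/(N-1)}$ is convex. By scaling, $J(v;K)^{N/(N-1)}=v\,\Phi(1/v)$, which is convex in $v$.
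\end{proof}

The exponent cannot be lowered for any $K$, since this power of $J$ is linear up to the volume of an inball.

\subsubsection{Minkowski regularization}
For $t>-\inr(K)$, let $K_t$ be the parallel body of $K$, that is, $K\oplus tB$ if $t\ge0$ and $\{x:x+|t|B\subset K\}$ if $t<0$.

\begin{theorem}[Convexity and regularity along the flow]\label{thm:flow}
Let $K\subset\R^N$ be a convex body. Then $J(v;K_t)/v$ is a convex function of $(\log v,t)$ on $\{t>-\inr(K),\ 0<v\le|K_t|\}$. The map $(v,t)\mapsto J(v;K_t)$ is of class $\mathrm C^1$ on $\{t>0,\ 0<v<|K_t|\}$.
\end{theorem}

\begin{proof}
We have $(1-\theta)K_s\oplus\theta K_t\subset K_{(1-\theta)s+\theta t}$ by \cite[Lem.~3.1.13]{Sch14}, so convexity follows from \eqref{eq:jointJ}.

Fix $t_0>0$ and $0<v_0<|K_{t_0}|$, and let $E$ be a convex minimizer for $J(v_0;K_{t_0})$. Let $X(x)=(x-\pi_K(x))/t_0$, where $\pi_K$ is the metric projection onto $K$. Since $0<|E|<|K_{t_0}|$, there is a smooth field $Y$, compactly supported in $\interior K_{t_0}$, with $\int_E\operatorname{div}Y\neq0$. For small $(a,b)$, the map $x\mapsto x+aX(x)+bY(x)$ is bi-Lipschitz and sends $K_{t_0}$ into $K_{t_0+a}$. By the area formula, the volume of the image of $E$ and the area of the image of $\partial E$ are smooth in $(a,b)$, and the former has nonzero derivative in $b$ at the origin.

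The implicit function theorem now gives a smooth function of $(v,t)$ which bounds $J(v;K_t)$ from above near $(v_0,t_0)$ and agrees with it at that point. A convex function with such a barrier at every point of an open set is differentiable there, and hence of class $\mathrm C^1$.
\end{proof}

\begin{remark}\label{rem:monotone}
Let $|\varrho B|=|K|$ and $v\le|K|$. For $t\ge0$, the body $\frac{\varrho}{\varrho+t}K_t$ equals $(1-\theta)K\oplus\theta\varrho B$ with $\theta=t/(\varrho+t)$. By Theorem~\ref{thm:joint}, its isoperimetric profile and all its concentration profiles at volume $v$ are convex in $\theta$. They are minimal at $\theta=1$, and thus nonincreasing in $t$.
\end{remark}

\subsubsection{Drops in convex potentials}

\begin{theorem}[Pr\'ekopa theorem for drops]\label{thm:drops}
Let $g\colon\R^N\times\R^d\to\R$ be convex, with $g(x,y)\to+\infty$ as $|x|\to\infty$ for each $y$, and let
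\[
e(v,y)=\inf\Bigl\{\,\Per(E)+\int_Eg(x,y)\,\mathrm dx:|E|=v\,\Bigr\}.
\]
Then $e(v,y)/v$ is a convex function of $(\log v,y)$, and the infimum is attained by a convex body. If $g(\cdot,y)$ is strictly convex, this is the only minimizer, up to null sets.
\end{theorem}

\begin{proof}
A coercive convex function grows at least linearly, so Corollary~\ref{cor:per} applies to all sets of finite energy. With $n=1$, it gives a minimizing sequence of convex bodies. This sequence is bounded by \eqref{eq:moment}, so a convex minimizer exists. Convexity of $e/v$ follows by taking a barycenter of two minimizers, because the tuple
\[
\bigl(g(\cdot,\theta_1y_1+\theta_2y_2),\ g(\cdot,y_1),\ g(\cdot,y_2)\bigr)
\]
is admissible.

Finally, let $E_1,E_2$ be minimizers for the same $(v,y)$, and let $C$ be a barycenter of them with equal weights. By property (ii) and Strassen's theorem \cite{Str65}, there are random vectors $X,X'$, with densities $\mathbf 1_C/v$ and $(\mathbf 1_{E_1}+\mathbf 1_{E_2})/(2v)$, such that $\mathbb E[X'\mid X]=X$. Minimality forces $\mathbb E\,g(X,y)=\mathbb E\,g(X',y)$. If $g(\cdot,y)$ is strictly convex, then $X'=X$ almost surely. The two densities agree, so $E_1=E_2=C$ up to null sets.
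\end{proof}

\section{Limits of the method}\label{sec:limits}

The Euclidean structure enters through \eqref{eq:ball} and \eqref{eq:identity}, which rest on the fact that the sublevel sets of $|x|^2$ plus an affine function are balls. By a linear change of variables, Theorem~\ref{thm:main} holds with any ellipsoid in place of $B$. The argument does not apply to a general convex body in place of $B$, and it leaves Almgren's question for general surface tensions open.

We have not determined the equality cases of Theorem~\ref{thm:main}. For this reason, Theorem~\ref{thm:joint} asserts that convex minimizers exist, but not that they are the only ones.

Finally, the rescaling in Remark~\ref{rem:monotone} does not preserve volume. For $J$ in the plane, the monotonicity theorem of \cite{FFS26} is stronger than that remark, and we make no claim about its volume-preserving form for $N\ge3$.

\begin{thebibliography}{99}

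\bibitem{ADM99} S.~Alesker, S.~Dar, and V.~Milman, \emph{A remarkable measure preserving diffeomorphism between two convex bodies in $\R^n$}, Geom. Dedicata 74 (1999).

\bibitem{AC09} F.~Alter and V.~Caselles, \emph{Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. 70 (2009).

\bibitem{ACC05} F.~Alter, V.~Caselles, and A.~Chambolle, \emph{A characterization of convex calibrable sets in $\R^N$}, Math. Ann. 332 (2005).

\bibitem{AGS08} L.~Ambrosio, N.~Gigli, and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{BDG26} I.~Bagagiolo, G.~De Philippis, and M.~Goldman, \emph{Uniqueness and convexity of liquid drops in the large mass regime}, arXiv:2612.16779.

\bibitem{CC06} V.~Caselles and A.~Chambolle, \emph{Anisotropic curvature-driven flow of convex sets}, Nonlinear Anal. 65 (2006).

\bibitem{DCT91} A.~Dembo, T.~M. Cover, and J.~A. Thomas, \emph{Information theoretic inequalities}, IEEE Trans. Inform. Theory 37 (1991).

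\bibitem{DG18} G.~De Philippis and M.~Goldman, \emph{A two-point function approach to connectedness of drops in convex potentials}, arXiv:1809.01513.

\bibitem{Din09} S.~Dinew, \emph{An inequality for mixed Monge--Amp\`ere measures}, Math. Z. 262 (2009).

\bibitem{DSS11} L.~D\"umbgen, R.~Samworth, and D.~Schuhmacher, \emph{Approximation by log-concave distributions, with applications to regression}, Ann. Statist. 39 (2011).

\bibitem{FFS26} Z.~Fattah, I.~Ftouhi, and G.~Saracco, \emph{Monotonicity and evolution of total isoperimetric profiles under Minkowski regularization}, arXiv preprint, October 2026.

\bibitem{FM11} A.~Figalli and F.~Maggi, \emph{On the shape of liquid drops and crystals in the small mass regime}, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{FGM03} M.~Fradelizi, A.~Giannopoulos, and M.~Meyer, \emph{Some inequalities about mixed volumes}, Israel J. Math. 135 (2003).

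\bibitem{IK24} E.~Indrei and A.~Karakhanyan, \emph{On the three-dimensional shape of a crystal}, arXiv:2406.00241.

\bibitem{Kuw03} E.~Kuwert, \emph{Note on the isoperimetric profile of a convex body}, in Geometric analysis and nonlinear partial differential equations, Springer, 2003.

\bibitem{LS22} G.~P. Leonardi and G.~Saracco, \emph{The isoperimetric problem in 2d domains without necks}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{Mag12} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{McC97} R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).

\bibitem{McC98} R.~J. McCann, \emph{Equilibrium shapes for planar crystals in an external field}, Comm. Math. Phys. 195 (1998).

\bibitem{RC98} J.-C. Rochet and P.~Chon\'e, \emph{Ironing, sweeping, and multidimensional screening}, Econometrica 66 (1998).

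\bibitem{Ros03} C.~Rosales, \emph{Isoperimetric regions in rotationally symmetric convex bodies}, Indiana Univ. Math. J. 52 (2003).

\bibitem{Sch14} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Str65} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. 36 (1965).

\bibitem{SZ97} E.~Stredulinsky and W.~P. Ziemer, \emph{Area minimizing sets subject to a volume constraint in a convex set}, J. Geom. Anal. 7 (1997).

\bibitem{Vil09} C.~Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
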